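\documentclass{amsart}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Willmore flow of graphs with large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior estimates for the Willmore flow of graphs in $\R^3$ which need neither smallness nor an energy bound: a space-time $L^p$ bound for the gradient, with $p$ finite, controls the gradient and all higher derivatives. We also answer the question of Koch and Lamm on large Lipschitz initial data. Below a finite threshold for the Lipschitz constant all initial data have a global smooth solution, and above it even local classical solutions can fail to exist. The problem remains ill-posed when the graph is allowed to evolve as an immersed surface.
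\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Willmore flow of two-dimensional graphs whose slope is not small. Koch and Lamm \cite{KL} solved this flow for all time when the initial function has a small Lipschitz constant, and they asked whether the smallness can be removed. The model for their question is the mean curvature flow. There Ecker and Huisken \cite{EH} derived interior estimates from the maximum principle and deduced global existence for all locally Lipschitz data. For the Willmore flow the known smoothing estimates are perturbative. They assume a small slope \cite{KL}, little concentration of curvature in $L^2$ \cite{KS}, or initial data which are $C^{1,\alpha}$ or Lipschitz close to smooth ones \cite{LSS,CHN}.

We show that the Willmore flow has interior estimates of Ecker--Huisken type, and that the existence theorem nevertheless fails.

The interior estimate (Theorem \ref{main}) bounds all derivatives of a solution $u$ in terms of its slope, however large the slope is. In particular, ancient solutions of bounded slope are planes. The estimate is stronger than scaling suggests. Although the critical norm is $\|Du\|_{L^\infty}$, a bound for $Du$ in $L^{100}$ of space-time suffices, so that we obtain an interior gradient estimate as well.

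For the initial value problem we find a number $M_*\in(0,\infty)$ with the following properties (Theorem \ref{threshold}). All data with Lipschitz constant below $M_*$ have a global solution with the decay rates of \cite{KL}. For every larger constant there are data, smooth away from one point, with no classical solution of bounded slope on any time interval.

The failure is not caused by the choice of coordinates. We construct smooth, uniformly Lipschitz functions which converge uniformly to zero, whose graphs evolve for all time as immersed surfaces, and whose area over the unit square tends to infinity at every positive time (Corollary \ref{inflation}). We also construct a Lipschitz surface from which no immersed Willmore flow with the scale invariant curvature bounds starts (Theorem \ref{none}).

The closest earlier results are for the stationary equation. Chen, Lamm, Li and Wu \cite{CLLW} recently proved a curvature estimate for Willmore graphs of bounded slope, using a measure carried by the zero set of the mean curvature. Luo and Sun \cite{LS} then showed that all entire Willmore graphs are planes. We use two rigidity statements from these papers, and we apply the nodal measure to graphs which solve no equation. This leads to a coercivity inequality for the gradient of the Willmore functional, which replaces the smallness assumption in the energy method.

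The paper is organized as follows.

Section 2 collects identities, rigidity theorems and standard facts about flows with bounded curvature.

Section 3 contains the coercivity inequality and the interior estimate.

In Section 4 we construct periodic graphs which the flow never flattens.

In Section 5 we combine these results to treat Lipschitz initial data.

The appendix supplies the Schauder theory used in Section 2.

\section{Preliminaries}

For an oriented immersion $f$ into $\R^3$ with normal $\nu$ we write $A=\langle D^2f,\nu\rangle$, $H=\operatorname{tr}A$, $A^\circ$ for the trace-free part, $K$ for the Gauss curvature and $\mu$ for the area measure. The operators $\nabla,\dv,\Delta$ are intrinsic and $D$ is the euclidean derivative. We put
\[
W=\Delta H+|A^\circ|^2H,\qquad w=\langle\nu,e_3\rangle,\qquad Q=\max_{0\le k\le3}|\nabla^kA|^{\frac1{k+1}} .
\]
A \emph{Willmore surface} satisfies $W=0$. A \emph{Willmore flow} is a smooth family of immersions with $\partial_tf=-W\nu$.

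On the graph of $u$ we take the upward normal and set $v=1/w=\sqrt{1+|Du|^2}$, so that $d\mu=v\,dx$. The equation studied in \cite{KL} is
\begin{equation}\label{flow}
u_t+vW=0 .
\end{equation}
A solution becomes a Willmore flow when we follow its normal trajectories, which have speed $|W|$. We identify points of a graph with their projections. An intrinsic ball of radius $r$ about $x$ lies over the disc $B_r(x)\subset\R^2$. We write $P_r(x,t)=B_r(x)\times(t-r^4,t]$ and omit centres at the origin.

Dilating space by $s$ and time by $s^4$ preserves the flow and the integrals $\int|A|^2d\mu$ and $\iint W^2d\mu\,dt$. It multiplies $|A|$ and $Q$ by $s^{-1}$ and $\|W\|_{L^2(\mu)}$ by $s^{-2}$.

\subsection{The nodal measure}
Let $e$ be the tangential part of $e_3$. The identities $\nabla w=-Ae$, $\nabla e=wA$ and $\dv A^\circ=\frac12\nabla H$ give the conservation law for vertical translations (see \cite{Ri,CLLW}),
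\begin{equation}\label{cons}
\dv(w\nabla H+HA^\circ e)=wW .
\end{equation}
On every smooth surface, Kato's inequality shows that
\[
\sigma=\big(\Delta|H|-\sgn(H)\Delta H\big)\mu
\]
is a nonnegative Radon measure. Dilation by $s$ multiplies it by $s^{-1}$. For Willmore surfaces it is the nodal measure of \cite{CLLW}. For test functions $\zeta$ the definition gives
\begin{equation}\label{kato}
\int|H|(\Delta\zeta+|A^\circ|^2\zeta)\,d\mu=\int\zeta\,d\sigma+\int\sgn(H)W\zeta\,d\mu .
\end{equation}
Since $\nabla|H|=\sgn(H)\nabla H$ almost everywhere, \eqref{cons} implies
\[
\dv(w\nabla|H|+|H|A^\circ e)\,\mu=w\sigma+\sgn(H)wW\mu .
\]
On a graph we test this with $0\le\zeta\in C^\infty_c(\R^2)$. We integrate the first term by parts twice and use $|\Delta\zeta|\le C(|D^2\zeta|+|A||D\zeta|)$ to get
\begin{equation}\label{flux}
\int\zeta w\,d\sigma\le\int|W|\zeta\,dx+C\int\big(|A|^2|D\zeta|+|A||D^2\zeta|\big)d\mu .
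\end{equation}

We need the following two rigidity results. Part (i) is \cite[Lemma 2.2]{LS}. Part (ii) is contained in \cite[Theorem 1.4(iii)]{CLLW}, which extends a theorem of Chen and Lamm \cite{CL}.

\begin{theorem}\label{rigid}
A complete connected oriented Willmore surface in $\R^3$ with $w\ge0$ is a plane if
\begin{itemize}
\item[(i)] $(\Delta+|A^\circ|^2)|H|=0$ in distributions, or
\item[(ii)] $\int|A|^2d\mu<\infty$.
\end{itemize}
\end{theorem}

They will be applied to the following limits.

\begin{lemma}\label{compact}
Consider smooth graphs over $\overline B_{R_j}$, $R_j\to\infty$, with $|A|\le2$ and $\|W\|_{L^2(\mu)}\to0$. After vertical translations, a subsequence converges locally in $C^2$, as pointed immersions based over the origin, to a smooth complete connected Willmore surface with $w\ge0$.
\end{lemma}
\begin{proof}
Near each point the surfaces are graphs over a tangent disc of fixed size, with uniform $C^{1,1}$ bounds. In these charts the equation $\Delta H=W-|A^\circ|^2H$ bounds $H$ locally in $W^{2,2}\subset C^{0,1/2}$. Schauder estimates for the mean curvature equation then bound the charts in $C^{2,1/2}$. A complete limit is obtained as in \cite{La}. It satisfies $W=0$, and alternating between the two equations shows that it is smooth.
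\end{proof}

\subsection{Flows with bounded curvature}
The next two lemmas are standard and are proved in the appendix.

\begin{lemma}\label{schauder}
Let $f$ be a Willmore flow on $U\times[0,T]$ with $Q\le\Lambda$. Suppose that at some time the closed ball of radius $r$ about $p$ is compact in $U$. Then $|\nabla^kA|(p,t)\le C(k,\Lambda,r,T)$ for $t\ge T/2$. If $|\nabla^lA|\le a_l$ at $t=0$ for all $l$, the estimate holds for all $t\in[0,T]$, with a constant depending also on $(a_l)$.
\end{lemma}

\begin{lemma}\label{persist}
There is $c_1\in(0,1)$ with the following property. Let $f$ be a Willmore flow on $U\times[-1,0]$ with $Q\le2$ and $Q(p,0)=1$, such that the closed ball of radius $2$ about $p$ at time $0$ is compact in $U$. Then for every $t\in[-c_1,0]$ we have $Q(p,t)\ge\frac12$, and $|A|(\cdot,t)\ge c_1$ at some point within distance $1$ of $p$.
\end{lemma}

Let $\mathcal D$ be the set of smooth functions on $\R^2$ whose derivatives of every positive order are bounded. A Willmore flow on $\R^2\times[0,T]$ is \emph{regular} if $f(x,0)=(x,\varphi(x))$ with $\varphi\in\mathcal D$ and every $|\nabla^kA|$ is bounded. We use the following classical facts, whose source is recalled in the appendix.

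Each $\varphi\in\mathcal D$ has a unique maximal flow $F_\varphi$ on an interval $[0,T_\varphi)$ which is regular on compact subintervals. If $T_\varphi<\infty$, then $Q$ is unbounded. Among functions with given periods, $F_\varphi$ depends continuously on $\varphi$ in $C^\infty$ on compact time intervals. Finally, local bounds for all $\nabla^kA$ and for the derivatives of the initial graph give local bounds for all derivatives of $f$, and hence smooth compactness.

\section{Interior estimates}

Our main estimate is the following.

\begin{theorem}\label{main}
Let $u$ be a smooth solution of \eqref{flow} on $P_R(x_0,t_0)$ with
\[
R^{-6}\int_{P_R(x_0,t_0)}|Du|^{100}\,dx\,dt\le\Lambda .
\]
Then for every $k\ge1$ we have
\[
|D^ku(x_0,t_0)|\le C(k,\Lambda)R^{1-k}.
\]
\end{theorem}

There is no restriction on $\Lambda$. We have not tried to optimize the exponent $100$; what matters is that it is finite. For time-independent solutions of bounded slope the theorem reduces to \cite[Theorem 1.1]{CLLW}.

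\begin{corollary}\label{cor}
Let $u$ be a smooth solution of \eqref{flow}.
\begin{itemize}
\item[(i)] If $|Du|\le L$ on $\R^2\times(0,T)$, then $|D^ku|\le C(k,L)t^{\frac{1-k}4}$ for all $k\ge1$. In particular $u$ lies in the space $X_T$ of \cite{KL}.
\item[(ii)] If $Du$ is bounded on $\R^2\times(-\infty,0)$, then $u$ is affine and independent of $t$.
\item[(iii)] If $\Omega\subset\R^2$ is open and $Du\in L^{100}(\Omega\times(0,T))$, then $u$ extends smoothly to $\Omega\times(0,T]$.
\end{itemize}
\end{corollary}
\begin{proof}
Take $R=t^{1/4}$ for (i), let $R\to\infty$ for (ii), and fix a small $R$ for (iii). Time derivatives are controlled by the equation.
\end{proof}

Codimension one is essential. The product of a line with a helix of curvature $\kappa$ and torsion $\kappa/\sqrt2$ is a stationary entire graph of bounded slope in $\R^4$.

The proof of Theorem \ref{main} has three steps. We first prove a coercivity inequality for arbitrary graphs. It gives a local energy bound which does not involve initial data. The energy bound in turn limits the number of times the curvature can increase by a fixed factor.

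\subsection{A coercivity inequality}
In this subsection $u$ is an arbitrary smooth function. The next two results follow the scheme of \cite[Section 3]{CLLW}; see also \cite[Lemma 2.3]{LS}. What we add is the term $W$ and the polynomial dependence on the slope.

\begin{lemma}\label{nodal}
There is an absolute constant $C_0\ge1$ with the following property. Let $s>0$, $B=B_{C_0/s}(x)$ and $u\in C^\infty(\overline B)$. If $|A|(x)\ge s$ and $\|W\|_{L^2(B,\mu)}\le s^2/C_0$, then $\sigma(B)\ge s/C_0$.
\end{lemma}
\begin{proof}
Otherwise scaling gives graphs over $\overline B_j$ with $|A|(0)\ge1$, $\|W\|_{L^2(\mu)}\le1/j$ and $\sigma(B_j)<1/j$. Let $y_j$ maximize $(j-|y|)|A|(y)$, and put $d_j=j-|y_j|$ and $s_j=|A|(y_j)$. Then $s_jd_j\ge j$, $s_j\ge1$ and $|A|\le2s_j$ on $B_{d_j/2}(y_j)$. Dilating by $s_j$ about $y_j$ increases neither $\|W\|_{L^2(\mu)}$ nor $\sigma$. By Lemma \ref{compact} we obtain a complete Willmore surface with $w\ge0$ and $|A|=1$ at the base point. Passing to the limit in \eqref{kato} gives $(\Delta+|A^\circ|^2)|H|=0$. This contradicts Theorem \ref{rigid}(i).
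\end{proof}

\begin{lemma}\label{poly}
If $u\in C^\infty(\overline B_1)$, $v\le L$ and $\|W\|_{L^2(\mu)}\le1$, then $|A|(0)\le CL^6$.
\end{lemma}
\begin{proof}
Let $\frac12\le\rho<\rho+2d\le1$ and $S=\sigma(B_{\rho+2d})$. If $s\ge C_0/d$, Lemma \ref{nodal} applies at every $x\in B_{\rho+d}$ with $|A|(x)\ge s$. Vitali's covering lemma therefore gives
\[
|\{x\in B_{\rho+d}:|A|(x)\ge s\}|\le Cs^{-3}S .
\]
Integrating this for $s\ge C_0/d+S^{1/3}$, we find
\[
\int_{B_{\rho+d}}|A|^2dx\le C(d^{-2}+S^{2/3}).
\]
Now use \eqref{flux} with a cut-off function between $B_\rho$ and $B_{\rho+d}$. Since $w\ge1/L$ and $d\mu\le L\,dx$,
\[
\sigma(B_\rho)\le CL^2\big(d^{-3}+d^{-1}S^{2/3}\big)\le\tfrac12\sigma(B_{\rho+2d})+CL^6d^{-3}.
\]
The usual iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} yields $\sigma(B_{1/2})\le CL^6$. By Lemma \ref{nodal} with $s=|A|(0)$, either $s\le2C_0$ or $s\le C_0\sigma(B_{1/2})$.
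\end{proof}

Because the dependence on $L$ is polynomial, the slope bound can be replaced by an integral bound.

\begin{lemma}\label{lp}
If $u\in C^\infty(\overline B_1)$ and $\|W\|_{L^2(\mu)}\le1$, then
\[
|A|(0)\le CN^{\frac6{85}},\qquad\text{where }N=\int_{B_1}v^{100}dx .
\]
\end{lemma}
\begin{proof}
Let $y$ maximize $(1-|x|)^{2/85}v(x)$, and put $d=1-|y|$ and $L=v(y)$. Then $v\le2L$ on $B_{d/2}(y)$. Lemma \ref{poly}, applied on discs of radius $d/4$, gives $|A|\le a:=CL^6/d$ on $B_{d/4}(y)$, where we take $C\ge4$.

Since $|\nabla w|\le|A|$, we have $w\le2/L$ on the intrinsic ball of radius $(La)^{-1}$ about $y$. By the curvature bound this ball has area at least $c(La)^{-2}$. Hence
\[
N=\int w^{-99}d\mu\ge cL^{99}(La)^{-2}\ge cL^{85}d^2 .
\]
By the choice of $y$ it follows that $v\le CN^{1/85}$ on $B_{1/2}$. We conclude by applying Lemma \ref{poly} on $B_{1/2}$.
\end{proof}

For the rest of this section we write
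\[
\eta=(1-|x|^2)_+,\qquad N=\int_{B_1}v^{100}dx,\qquad I=\int W^2\eta^6d\mu .
\]

\begin{proposition}\label{coercive}
Every $u\in C^\infty(\overline B_1)$ satisfies
\[
\int|A|^4\eta^4d\mu\le C\big(N^{\frac13}I^{\frac23}+N\big).
\]
\end{proposition}
\begin{proof}
We first take $u\in C^\infty(\overline B_2)$ and put $N'=\int_{B_2}v^{100}dx$ and $I'=\int_{B_2}W^2d\mu$. For $x\in B_1$ define the maximal functions
\[
F(x)=\sup_{r\le1}r^{-2}\int_{B_r(x)}W^2v\,dy,\qquad G(x)=\sup_{r\le1}r^{-2}\int_{B_r(x)}v^{100}dy .
\]
With $r=(1+F(x))^{-1/6}$ we have $r^4\int_{B_r(x)}W^2d\mu\le1$. Lemma \ref{lp} on $B_r(x)$ gives $|A|(x)\le Cr^{-1}G(x)^{6/85}$. Moreover $1\le v^{100}\le G$ and $\frac{24}{85}+\frac1{100}<\frac3{10}$. Therefore
\[
|A|^4v\le CG^{\frac3{10}}(1+F)^{\frac23}\qquad\text{on }B_1 .
\]
The sum of the exponents is $q=\frac{29}{30}<1$. The weak $L^1$ estimate for maximal functions thus gives $\int_{B_1}G^q\le CN'^q$ and $\int_{B_1}(1+F)^q\le C(1+I')^q$. By H\"older's inequality and $N'\ge1$,
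\[
\int_{B_1}|A|^4d\mu\le CN'^{\frac3{10}}(1+I')^{\frac23}\le C\big(N'^{\frac13}I'^{\frac23}+N'\big).
\]

Now cover $B_1$ by discs $B_{\rho_i}(x_i)$ with $\rho_i=(1-|x_i|)/4$ whose doubles have bounded overlap. Let $N_i$ and $I_i$ be the integrals of $v^{100}dx$ and $W^2d\mu$ over the doubles, on which $\eta$ is comparable to $\rho_i$. After scaling, the last inequality reads
\[
\rho_i^4\int_{B_{\rho_i}(x_i)}|A|^4d\mu\le C\big(N_i^{\frac13}(\rho_i^6I_i)^{\frac23}+N_i\big).
\]
We sum over $i$ and use H\"older's inequality.
\end{proof}

\subsection{The local energy}
We localize the energy identity as in \cite{KS}, and absorb the error terms with Proposition \ref{coercive}.

\begin{proposition}\label{energy}
Every smooth solution of \eqref{flow} on $\overline P_1$ satisfies
\[
\sup_{-\frac12\le t\le0}\int_{B_{1/2}}|A|^2d\mu+\int_{-\frac12}^0\int_{B_{1/2}}W^2d\mu\,dt\le C\int_{P_1}v^{100}dx\,dt .
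\]
\end{proposition}
\begin{proof}
Under a normal velocity $V$ we have $\partial_tH=\Delta V+|A|^2V$ and $\partial_td\mu=-HV\,d\mu$. We regard $\phi=\eta^6$ as a function on $\R^3$ and take $V=-W$. For $Y=\int(1+H^2)\phi\,d\mu$ this gives
\[
Y'+2I=-\int W\Big(4\langle\nabla H,\nabla\phi\rangle+2H\Delta\phi+(1+H^2)\langle D\phi,\nu\rangle-H\phi\Big)d\mu .
\]
We have $|D\phi|\le C\eta^5$ and $|\Delta\phi|\le C(\eta^4+|H|\eta^5)$. Also $H^2\eta^2\le H^4\eta^4+1$ and $\mu(B_1)\le N$. Hence the right hand side is at most
\[
\tfrac14I+C\int\big(|\nabla H|^2+|A|^4\big)\eta^4d\mu+CN .
\]
Multiplying $\Delta H=W-|A^\circ|^2H$ by $H\eta^4$ and integrating, we get for every $\eps>0$
\[
\int|\nabla H|^2\eta^4d\mu\le\eps I+C_\eps\Big(\int|A|^4\eta^4d\mu+N\Big).
\]
Proposition \ref{coercive} and Young's inequality now give
\begin{equation}\label{ode}
Y'+I\le CN .
\end{equation}
The same proposition and the Cauchy--Schwarz inequality give
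\[
Y\le N+N^{\frac12}\Big(\int H^4\eta^4d\mu\Big)^{\frac12}\le C\big(N^{\frac23}I^{\frac13}+N\big).
\]
With $\tau=1+t\in[0,1]$ it follows that $2\tau Y\le\frac12\tau^3I+CN$. Together with \eqref{ode} this yields
\[
(\tau^2Y)'+\tfrac12\tau^2I\le CN .
\]
Integration from $t=-1$ bounds $\sup\tau^2Y$ and $\int\tau^2I\,dt$ by $C\int N\,dt$.

It remains to pass from $H$ to $A$. Near the closed upper hemisphere the area form of $S^2$ equals $d\alpha$ for a smooth one-form $\alpha$. Thus $K\,d\mu=d(\nu^*\alpha)$ with $|\nu^*\alpha|\le C|A|$. Let $\zeta$ be a cut-off function between $B_{1/2}$ and $B_{3/4}$. From $|A|^2=H^2-2K$ and Stokes' theorem we get
\[
\int|A|^2\zeta^2d\mu\le\int H^2\zeta^2d\mu+C\int|A|\zeta|D\zeta|\,d\mu .
\]
Hence $\int|A|^2\zeta^2d\mu\le CY$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
After halving $R$, translating and scaling, we may assume that $u$ is smooth on $\overline P_1$ and that both quantities in Proposition \ref{energy} are bounded by $\Lambda_1=\Lambda_1(\Lambda)$. The constants below depend only on $\Lambda$.

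There are $R_1,\eps>0$ such that for every smooth graph over $\overline B_{R_1}(x)$
\begin{equation}\label{gap}
|A|\le2,\quad|A|(x)\ge c_1,\quad\int|A|^2d\mu\le\Lambda_1\qquad\Longrightarrow\qquad\int W^2d\mu\ge\eps .
\end{equation}
Otherwise Lemma \ref{compact} would produce a nonflat surface contradicting Theorem \ref{rigid}(ii). No bound on the slope enters here.

On $\overline P_{1/2}$ define
\[
d(x,t)=\min\big\{\tfrac12-|x|,(t+\tfrac1{16})^{\frac14}\big\},\qquad m(t)=\max_{|x|\le\frac12,\ -\frac1{16}\le s\le t}(dQ)(x,s).
\]
The function $m$ is continuous and nondecreasing, and $m(-\frac1{16})=0$. For each $j\in\N$ with $8^j\le m(0)$ let $t_j$ be the first time at which $m=8^j$. The maximum is then attained at a point $(x_j,t_j)$, where we denote the values of $d$ and $Q$ by $d_j$ and $Q_j$. On $P_{d_j/2}(x_j,t_j)$ we have $d\ge d_j/2$, and hence $Q\le2Q_j$.

Dilating by $Q_j$ about $(x_j,t_j)$ gives a solution on $P_{8^j/2}$ with $Q\le2$ and $Q(0,0)=1$. Its normal trajectories have bounded speed. If $j\ge j_0(\Lambda)$, we can therefore apply Lemma \ref{persist}, and then \eqref{gap} at the points which the lemma provides. In the original variables we obtain two conclusions on the interval $J_j=[t_j-c_1Q_j^{-4},t_j]$.

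First, $m\ge8^j/4>8^{j-1}$ on $J_j$. Thus $J_j\subset(t_{j-1},t_j]$, and these intervals are disjoint. Second, by scale invariance,
\[
\int_{J_j}\int_{B_{1/2}}W^2d\mu\,dt\ge c_1\eps .
\]
So at most $\Lambda_1/(c_1\eps)$ indices $j\ge j_0$ occur. This means that $m(0)\le C$, and hence $Q\le C$ on $P_{1/4}$. Lemma \ref{schauder} now bounds all $|\nabla^kA|$ at $(0,0)$.

Finally let $\delta=w(0,0)$. On $P_{1/4}$ the gradient of $w$ and its derivative along normal trajectories are bounded. Therefore $w\le2\delta$ on a set of $d\mu\,dt$-measure at least $c\delta^3$, and
\[
C\ge\int_{P_1}v^{100}dx\,dt=\iint_{P_1}w^{-99}d\mu\,dt\ge c\delta^{-96}.
\]
This bounds $Du(0,0)$. The bounds for $\nabla^kA$ then give those for the higher derivatives of $u$.
\end{proof}

\section{Periodic graphs}

In this section $\varphi$ is a smooth, even, $2$-periodic function of $x_1$. By uniqueness $F_\varphi$ inherits these symmetries. It is the product of a line with a plane curve moving with normal velocity $-W$, where $W=\kappa_{ss}+\frac12\kappa^3$.

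We describe half a period of this curve by its tangent angle $\theta:[0,\ell]\to\R$ as a function of arclength, so that $\kappa=\theta_s$ and $w=\cos\theta$. The symmetries and continuity in time give
\begin{equation}\label{arc}
\theta=\kappa_s=0\ \text{ at }s=0,\ell,\qquad\int_0^\ell\cos\theta\,ds=1 .
\end{equation}
We call a smooth $\theta$ with these properties an \emph{arc}. Note that $\ell\ge1$. With $E=\int_0^\ell\kappa^2ds$ and, in this section, $I=\int_0^\ell W^2ds$, we have along the flow
\begin{equation}\label{dE}
E'=-2I,\qquad|\ell'|=\Big|\int_0^\ell\kappa W\,ds\Big|\le\sqrt{EI}.
\end{equation}
Finally we set
\[
\Gamma(\theta)=\int_0^\theta\sqrt{\cos\vartheta}\,d\vartheta\quad(|\theta|\le\tfrac\pi2),\qquad c_0=2\Gamma(\tfrac\pi2).
\]

\begin{theorem}\label{periodic}
There are smooth, even, $2$-periodic functions $\varphi_1,\varphi_2$ of $x_1$ whose flows exist for all time and have the following properties.
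\begin{itemize}
\item[(i)] Along $F_{\varphi_1}$ we have $E(t)\ge c_0^2$ for all $t$, and $t^{1/4}\sup|A|\to\infty$ as $t\to\infty$.
\item[(ii)] The flow $F_{\varphi_2}$ has $w<0$ somewhere, and $\ell(t)\to\infty$ as $t\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{inflation}
For $i=1,2$ the functions $\frac1{2j}\varphi_i(2jx)$, $j\in\N$, have a fixed Lipschitz constant and converge uniformly to zero. Their flows are smooth for all time. At every time $t>0$, the part of the surface over $[0,1)^2$ has Willmore energy tending to infinity with $j$ if $i=1$, and area tending to infinity with $j$ if $i=2$.
\end{corollary}
\begin{proof}
By periodicity and scaling, $\int H^2d\mu$ over this part equals $4j^2E(16j^4t)$, and its area equals $\ell(16j^4t)$.
\end{proof}

Fourth order flows are known to lose the graph property; see \cite{EM} for surface diffusion and \cite{MR} for elastic flows. That alone leaves open whether the immersed flow obeys estimates in terms of the initial slope, and Corollary \ref{inflation} shows that it does not. The evolution of arcs is the elastic flow between two parallel lines studied in \cite{WW,DGNWW}. Global existence is known there, as is convergence when the length stays bounded, and unbounded growth was observed numerically. We need to prove that such growth occurs for initial curves which are graphs. The substitution $\Gamma(\theta)$ is taken from \cite{DG}.

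\begin{lemma}\label{arcs}
There is $\ell_0\ge1$ such that the following hold.
\begin{itemize}
\item[(a)] An arc with $\max|\theta|=\frac\pi2$ has $E\ge c_0^2$.
\item[(b)] An arc with $E\le c_0^2$, on which $\cos\theta>0$ outside a finite set, has $\ell\le\ell_0$.
\item[(c)] A sequence of arcs with $E$ and $\ell$ bounded and $I\to0$ subconverges in $C^2$ to an arc on which $\cos\theta>0$ outside a finite set.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By \eqref{arc} we have $c_0\le\int_0^\ell|\kappa|\sqrt{\cos\theta}\,ds\le\sqrt E$.

(b) Here $|\theta|\le\frac\pi2$. We regard $g=\Gamma(\theta)$ as a function of $x=\int_0^s\cos\theta\in[0,1]$. Then $g\in H^1_0(0,1)$ and
\begin{equation}\label{graph}
E=\int_0^1g'^2dx,\qquad\ell=\int_0^1\frac{dx}{\cos\theta}.
\end{equation}
Moreover $\cos\theta$ is comparable to $z^{2/3}$, where $z=\frac{c_0}2-|g|$.

We may assume that $b=\max|g|=g(x_0)$ and that $b\ge c_0/4$, since otherwise $\cos\theta$ is bounded below. Put $\delta=\frac{c_0}2-b$. Let $h$ be the piecewise linear function with values $0,b,0$ at $0,x_0,1$. It is orthogonal to $g-h$ in $H^1_0$, and $\int h'^2\ge4b^2$. Hence
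\[
\int_0^1(g'-h')^2dx\le c_0^2-4b^2\le4c_0\delta .
\]
With $r=|x-x_0|$ we have $0\le h\le b-br$, and so $|g|\le b-br+2\sqrt{c_0\delta r}$. Since $0\le\delta\le z$, this gives $br\le z+2\sqrt{c_0zr}$, that is, $r\le Cz$. Thus $\ell\le C\int_0^1|x-x_0|^{-2/3}dx\le\ell_0$.

(c) We have $\int\kappa_s^2=\frac12\int\kappa^4-\int\kappa W$ and $\sup\kappa^2\le E+2\sqrt E\|\kappa_s\|_{L^2}$. These bound $\kappa$ in $H^1$, and the definition of $W$ then bounds it in $H^2$. A subsequence therefore converges to an arc with $W=0$. On this arc
\[
\kappa_s\cos\theta+\tfrac12\kappa^2\sin\theta\qquad\text{and}\qquad\tfrac12\kappa^2\cos\theta-\kappa_s\sin\theta
\]
are constant. Evaluating them at $s=0$ gives $\kappa^2=\kappa(0)^2\cos\theta$. If $\kappa(0)=0$, then $\theta\equiv0$. Otherwise $\cos\theta\ge0$, and the zeros of $\kappa$ are isolated by uniqueness for the equation $\kappa_{ss}=-\frac12\kappa^3$.
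\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
All the flows in question are global. Indeed, if $T_\varphi<\infty$, there are times $t_j\to T_\varphi$ at which $Q$ attains its maximum $Q_j$ over $[0,t_j]$, with $Q_j\to\infty$. By Lemma \ref{persist} and $|\kappa_s|\le Q_j^2$, we have $|\kappa|\ge cQ_j$ on an interval of length $c/Q_j$. Then $E(t_j)\ge cQ_j$, contrary to \eqref{dE}.

By Lemma \ref{arcs}(a), the arcs with $E<c_0^2$ form two disjoint open sets
\[
\mathcal U_-=\{E<c_0^2,\ \max|\theta|<\tfrac\pi2\},\qquad\mathcal U_+=\{E<c_0^2,\ \max|\theta|>\tfrac\pi2\}.
\]
Since $E$ does not increase, a flow which enters one of them stays in it.

We next find a graph whose flow enters $\mathcal U_+$. For small $\omega>0$ consider on $[0,1]$ the function
\[
\min\Big\{\frac{c_0}2,\ \frac{c_0x}{1-\omega},\ \frac{c_0(1-x)}{1-\omega}\Big\}.
\]
We extend it to an odd $2$-periodic function and mollify with an even kernel, so that it still equals $c_0/2$ on an interval. We then multiply by $a\in[0,1)$ and call the result $g$. The function $\varphi=\int_0^{x_1}\tan\Gamma^{-1}(g)$ is smooth, even and $2$-periodic. By \eqref{graph} its energy is at most $c_0^2/(1-\omega)$, while its length varies continuously from $1$ to $\infty$ with $a$. We choose $a$ such that $\ell(0)=\ell_0+2$. Then $E(0)>c_0^2$ by Lemma \ref{arcs}(b).

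Let $t_\omega$ be the largest $t\in[0,1]$ with $E(t)\ge c_0^2$. By \eqref{dE}, as $\omega\to0$,
\[
\int_0^{t_\omega}I\,dt\to0,\qquad\sup_{t\le t_\omega}|\ell(t)-\ell_0-2|\to0 .
\]
Suppose that $t_\omega=1$ for a sequence $\omega\to0$. Choosing times at which $I\to0$, we get from Lemma \ref{arcs}(c) an arc with $E=c_0^2$ and $\ell=\ell_0+2$ which contradicts Lemma \ref{arcs}(b). So $t_\omega<1$ for small $\omega$. Shortly after $t_\omega$ we have $E<c_0^2$ and $\ell>\ell_0$. By Lemma \ref{arcs}(b) the arc is not in $\mathcal U_-$, so it lies in $\mathcal U_+$. We let $\varphi_2$ be such a function $\varphi$. Its flow has $w<0$ somewhere.

Suppose that $\ell(t_j)$ is bounded along $F_{\varphi_2}$ for a sequence $t_j\to\infty$. Since $\int_0^\infty I\,dt<\infty$, there are times in $[t_j,t_j+1]$ at which $I\to0$ and $\ell$ is bounded. The limit arc from Lemma \ref{arcs}(c) has $E<c_0^2$ and $\max|\theta|=\frac\pi2$. This contradicts Lemma \ref{arcs}(a) and proves (ii).

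For (i) consider the initial data $a\varphi_2$ with $a\in[0,1]$. The parameters whose flows enter $\mathcal U_-$ and $\mathcal U_+$ form two disjoint relatively open sets, containing $0$ and $1$ respectively. Some $a$ belongs to neither, and we put $\varphi_1=a\varphi_2$. Then $E(t)\ge c_0^2$ for all $t$. From \eqref{dE} and $\int_0^\infty I\,dt<\infty$ we get $\ell(t)=o(t^{1/2})$. Hence $t^{1/2}\sup\kappa^2\ge c_0^2t^{1/2}/\ell(t)\to\infty$.
\end{proof}

\section{Lipschitz initial data}

Let $u_0$ be Lipschitz. By a \emph{classical solution} with initial value $u_0$ we mean a smooth solution of \eqref{flow} on $\R^2\times(0,T)$ which converges locally uniformly to $u_0$ as $t\to0$, and which is smooth up to $t=0$ on every open set where $u_0$ is smooth.

\begin{theorem}\label{threshold}
There is $M_*\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] If $M<M_*$, every $u_0$ with $\|Du_0\|_{L^\infty}\le M$ has a global classical solution which satisfies
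\[
|D^ku|\le C(k,M)t^{\frac{1-k}4}\qquad\text{for all }k\ge1 .
\]
\item[(ii)] If $M>M_*$, there is a compactly supported $u_0\in C^\infty(\R^2\setminus\{0\})$ with Lipschitz constant at most $M$ which has no classical solution of bounded slope on any time interval.
\end{itemize}
\end{theorem}

Thus the smallness assumption in \cite[Theorem 3.1]{KL} cannot be dropped, and local solvability is lost at the same Lipschitz constant as global solvability. We do not compute $M_*$, and we make no claim about the case $M=M_*$ or about uniqueness in (i). Part (ii) does not address solutions which attain the smooth part of $u_0$ only in a weak sense.

For immersed flows we have the following result.

\begin{theorem}\label{none}
There is a compactly supported Lipschitz function $u_0\in C^\infty(\R^2\setminus\{0\})$ such that for no $T>0$ is there a Willmore flow $f$ on $(\R^2\setminus\{0\})\times[0,T)$ with
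\[
f(x,0)=(x,u_0(x))\qquad\text{and}\qquad\sup t^{\frac14}Q<\infty .
\]
\end{theorem}

No completeness or embeddedness is assumed. The bound on $Q$ is the one satisfied by the solutions of \cite{KL} and, by Corollary \ref{cor}, by all solutions of bounded slope. The proof uses only a punctured neighbourhood of the origin, so it also yields closed Lipschitz surfaces with the same property.

Both theorems rest on two lemmas. The first is modelled on local estimates for the Ricci flow such as those in \cite{Ch}.

\begin{lemma}\label{local}
Let $f$ be a Willmore flow on $B_1\times[0,T]$ with $t^{1/4}Q\le\Lambda$ and $f(x,0)=(x,\varphi(x))$, where $|D^l\varphi|\le a_l$ for all $l\ge1$. Then
\[
|\nabla^kA|(0,t)\le C(k,\Lambda,T,(a_l))\qquad\text{for }0\le t\le T .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{schauder} it suffices to bound $(\frac12-|x|)Q(x,t)$ on $\overline B_{1/2}\times[0,T]$. Suppose that its maximum tends to infinity along a sequence of flows. Let it be attained at $(x_j,t_j)$, and put $Q_j=Q(x_j,t_j)$. Then $Q_j\to\infty$.

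We translate $x_j$ and $f(x_j,0)$ to the origin and dilate by $Q_j$. This gives flows on $B_{R_j}\times[0,\Lambda^4]$, $R_j\to\infty$, with $Q\le2$ and with $Q=1$ at $(0,t_jQ_j^4)$, where $t_jQ_j^4\le\Lambda^4$. Their initial values subconverge smoothly to a plane. By Lemma \ref{schauder} the flows subconverge smoothly to a regular flow starting from that plane. By uniqueness this flow is static, which contradicts $Q=1$.
\end{proof}

\begin{lemma}\label{glue}
Let $0<M'<M$, and let $\psi_k\in\mathcal D$, $k\in\N$, satisfy $|D\psi_k|\le M'$. Then there is a compactly supported $u_0\in C^\infty(\R^2\setminus\{0\})$ with Lipschitz constant at most $M$ and the following property. Let $f$ be a Willmore flow on $(\R^2\setminus\{0\})\times[0,T)$ with $f(x,0)=(x,u_0(x))$, and suppose that
\begin{equation}\label{inherit}
t^{\frac14}Q\le\Lambda\qquad\text{and}\qquad w\ge\delta
\end{equation}
for some $\Lambda,\delta\in\R$. Then every $F_{\psi_k}$ satisfies \eqref{inherit} on its whole interval of existence.
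\end{lemma}
\begin{proof}
We may assume that $\psi_k(0)=0$. Choose logarithmic cut-off functions $0\le\chi_j\le1$ with compact support, equal to $1$ on $B_j$, such that $|x||D\chi_j|\le(M-M')/M'$. Then $|D(\chi_j\psi_k)|\le M$. We define
\[
u_0(x)=\sum_{j,k}\lambda_{jk}(\chi_j\psi_k)\Big(\frac{x-x_{jk}}{\lambda_{jk}}\Big).
\]
Here $x_{jk}$ and $0<\lambda_{jk}\le1/j$ are chosen so that the rescaled supports of the $\chi_j$ lie in disjoint closed discs in $B_1\setminus\{0\}$ which accumulate only at the origin.

Fix $k$ and $T'<T_{\psi_k}$. Dilating $f$ by $1/\lambda_{jk}$ about $x_{jk}$ gives, for large $j$, flows on $B_j\times[0,T']$. They start from the graph of $\psi_k$ and satisfy \eqref{inherit}. By Lemma \ref{local} all their curvature derivatives are bounded on $B_{j-1}\times[0,T']$, uniformly in $j$. A subsequence converges smoothly to a regular flow, which is $F_{\psi_k}$ by uniqueness. The bounds \eqref{inherit} pass to the limit.
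\end{proof}

\begin{proof}[Proof of Theorem \ref{none}]
Apply Lemma \ref{glue} with $\psi_k=\varphi_1$ for all $k$ and $\delta=-1$. A flow as in the theorem would make $t^{1/4}|A|$ bounded along $F_{\varphi_1}$, contrary to Theorem \ref{periodic}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Let $\delta(M)$ be the infimum of $w$ over all points and times of all flows $F_\varphi$ with $\varphi\in\mathcal D$ and $|D\varphi|\le M$. This function is nonincreasing, and we define
\[
M_*=\sup\{M:\delta(M)>0\}.
\]
Theorem \ref{periodic}(ii) shows that $M_*<\infty$.

To see that $M_*>0$, suppose that $F_\varphi$ is a regular flow of graphs $u$ of bounded slope on $[0,T]$. Duhamel's formula and \cite[Theorem 3.9]{KL} give
\[
\|u\|_{X_T}\le c\big(\|D\varphi\|_{L^\infty}+\|u\|_{X_T}^3\big),
\]
where $c\ge1$ is independent of $T$. The norm of $X_T$ dominates $\sup|Du|$. For this $u$ it is continuous in $T$ and tends to $\|D\varphi\|_{L^\infty}$ as $T\to0$. If $\|D\varphi\|_{L^\infty}$ is small, a continuity argument shows that $F_\varphi$ remains a graph with $|Du|\le2c\|D\varphi\|_{L^\infty}$ throughout $[0,T_\varphi)$. Hence $M_*>0$.

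(i) The mollifications $u_{0,j}$ of $u_0$ belong to $\mathcal D$ and have slope at most $M$. Their flows are complete and satisfy $w\ge\delta(M)>0$. The horizontal projection is therefore a covering map, and the flows are entire graphs $u_j$ of uniformly bounded slope. Corollary \ref{cor}(i) gives
\[
|D^ku_j|\le C(k,M)t^{\frac{1-k}4}.
\]
In particular the flows are global, $|\partial_tu_j|\le Ct^{-3/4}$ and $|u_j-u_{0,j}|\le Ct^{1/4}$. A subsequence converges smoothly on compact subsets of $\R^2\times(0,\infty)$ to a solution $u$ with the same bounds and with initial value $u_0$.

If $u_0$ is smooth near $\overline B_{2r}(x_0)$, Lemma \ref{local} bounds all $|\nabla^kA|$, uniformly in $j$ and for $t\le1$, along the normal trajectories which start in $B_r(x_0)$. Since trajectories move by at most $Ct^{1/4}$, these cover $B_{r/2}(x_0)$ for a fixed short time. Hence $u$ is smooth up to $t=0$ near $x_0$.

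(ii) Choose $M'\in(M_*,M)$. Since $\delta(M')\le0$, there are $\psi_k\in\mathcal D$ with $|D\psi_k|\le M'$ such that $w<1/k$ somewhere on $F_{\psi_k}$. Let $u_0$ be given by Lemma \ref{glue}, and suppose that it has a classical solution with $v\le L$ on $\R^2\times(0,T)$.

By Corollary \ref{cor}(i), $t^{1/4}Q$ is bounded and $|W|\le Ct^{-3/4}$. The normal trajectories which start in $\R^2\setminus\{0\}$ therefore exist on $[0,T)$. They define a Willmore flow satisfying \eqref{inherit} with $\delta=1/L$. Lemma \ref{glue} gives $w\ge1/L$ on every $F_{\psi_k}$, which is false for $k>L$.
\end{proof}

\appendix
\section{Local regularity and short-time existence}

\begin{proof}[Proof of Lemma \ref{schauder}]
The bound on $Q$ controls $|\partial_tf|=|W|$, $|\partial_t\nu|=|\nabla W|$ and the time derivative $2WA$ of the metric. In particular the metrics at different times are uniformly equivalent. So there is $\rho=\rho(\Lambda,r,T)>0$ such that, for $t,t_1\in[0,T]$ with $|t-t_1|\le\rho^4$, a neighbourhood of $p$ is the graph of a function $h(\cdot,t)$ over the disc of radius $\rho$ in the tangent plane at $(p,t_1)$. We may assume that $|Dh|\le1$, and $D^2h,\dots,D^5h$ are bounded. Equation \eqref{flow} has the form
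\[
h_t+g^{ij}(Dh)g^{kl}(Dh)D_{ijkl}h=b(Dh,D^2h,D^3h)
\]
with a smooth function $b$. It bounds $h_t$ and $Dh_t$. By interpolation, the spatial derivatives of $h$ up to order four are uniformly H\"older continuous in space and time. We now differentiate the equation repeatedly and apply the local Schauder estimates \cite{Ei}, in the interior for the first assertion and up to the initial time for the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{persist}]
By Lemma \ref{schauder} all derivatives of $A$ are bounded for $t\ge-\frac12$ on the ball of radius $\frac32$ about $p$. The time derivatives of $|\nabla^kA|^2$, $k\le3$, are then bounded as well, so $Q(p,t)\ge\frac12$ for small $|t|$. In a graph chart at $(p,t)$ the function $D^2h$ is bounded in $C^4$. If it were small in $C^0$, it would be small in $C^3$ by interpolation, and $Q(p,t)$ would be small.
\end{proof}

We finally recall why the facts about regular flows hold. Integrating the evolution equations of the metric and of the Christoffel symbols turns bounds for all $\nabla^kA$ into bounds for the derivatives of $f$. For a short time after $t_1$, a regular flow can therefore be written as a normal graph over the immersion $f(\cdot,t_1)$. Its height solves a scalar quasilinear uniformly parabolic equation of fourth order on $\R^2$, whose coefficients have bounded derivatives of all orders. Short-time existence, uniqueness and continuous dependence for such equations in bounded H\"older spaces are classical; see \cite{Ei} and, for the Willmore flow, \cite{LSS}. If $Q$ stays bounded on a finite time interval, Lemma \ref{schauder} allows the flow to be continued.

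\end{document}
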